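\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\ii{\mathrm i}
\def\dd{\mathrm d}
\def\tr{\operatorname{tr}}
\def\Ad{\operatorname{Ad}}
\def\Mon{\operatorname{Mon}}
\def\Vol{\operatorname{Vol}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\E{\mathcal E}
\def\Z{\mathcal Z}
\def\F{\mathscr F}
\def\t{\mathfrak t}
\def\vp{\varphi}
\def\wt{\widetilde}
\def\ov{\overline}
\def\Proof{\noindent{\bf Proof. }}
\def\QED{\hfill$\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\Large Opers with real monodromy and the generating function\\[3pt] of the Goldman symplectic structure}
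\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\bf Abstract\end{center}
We prove that the $G$-opers with real monodromy on a compact Riemann surface of genus $g\geq2$ form a discrete set, for every complex semisimple group $G$, and that they are distributed according to a Weyl law. Both properties are expected from the analytic Langlands correspondence, where these opers should form the spectrum of the quantum Hitchin system. Discreteness is part of a simultaneous uniformization theorem for opers, which extends theorems of Bers and Baba to all $G$. Its proof rests on the asymptotics of a generating function of the Goldman form, which we obtain from a uniform bound for a matrix analogue of the dilogarithm.

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$ and let $G$ be a connected complex semisimple group. The character variety $\mathcal M={\rm Hom}(\pi_1\Sigma,G)/\!\!/G$ has dimension
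$$d=(2g-2)\dim G,$$
and its smooth part carries the Goldman symplectic form \cite{Gol84}
\begin{equation}\label{Om}
\Omega(\delta_1A,\delta_2A)=\int_\Sigma\tr(\delta_1A\wedge\delta_2A).
\end{equation}

For punctured surfaces Bertola and Korotkin \cite{BK} wrote this form in Fock--Goncharov coordinates and singled out a symplectic potential. For $SL(2)$ they showed that a change of triangulation alters the potential by the differential of a dilogarithm. Coordinates for $SL(2)$ on closed surfaces were given in \cite{BKP}. The potential was introduced in order to study generating functions of monodromy maps.

On a closed surface the basic example of such a function is the generating function of the Lagrangian submanifold of opers. It is the Yang--Yang function of \cite{NRS} (see \cite{HRS} for higher rank), and it should govern the spectrum of the quantum Hitchin system. According to Teschner \cite{Tes} and Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}, the spectrum for the Langlands dual of $G$ should consist of the {\it real} $G$-opers, those whose monodromy is isomorphic to its complex conjugate. Real opers are therefore expected to form a discrete set, and their number should obey Weyl's law. To our knowledge both statements have been open beyond rank one. In this paper we prove them for every $G$.

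To state the results, let $X$ be a point of the Teichm\"uller space $\mathcal T$ of $\Sigma$, with canonical bundle $K$, and let $m_j$ be the exponents of $G$. The opers on $X$ are parametrized by the Hitchin base, on which $t>0$ acts by dilations:
$$B_X=\bigoplus_jH^0(X,K^{m_j+1}),\qquad \dim B_X=d/2,\qquad t\cdot q=(t^{m_j+1}q_j).$$
We write $\Mon(X,q)\in\mathcal M$ for the monodromy and put
\begin{align}
\mathcal R_X&=\big\{q\in B_X:\ \Mon(X,q)=\ov{\Mon(X,q)}\big\},\\
\Z&=\big\{(X,q,X',q'):\ \Mon(X,q)=\ov{\Mon(X',q')}\big\}.
\end{align}
A point of $\Z$ is a local system which is an oper both on $X$ and on the oppositely oriented surface $\ov{X'}$. The set $\Z$ is a complex analytic space over $\mathcal T\times\ov{\mathcal T}$.

\begin{theorem}\label{T1}
The fibres of $\Z\to\mathcal T\times\ov{\mathcal T}$ are discrete. In particular, $\mathcal R_X$ is a closed discrete subset of $B_X$.

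Every irreducible component of $\Z$ has dimension $6g-6$, and its projection to $\mathcal T\times\ov{\mathcal T}$ is open and surjective. Every real-analytic path in $\mathcal T\times\ov{\mathcal T}$ lifts to the component, starting from any prescribed point over its origin.
\end{theorem}

In Section \ref{Storus} we define a measure $\mu$ on $B_X$ by means of periods. It has a smooth positive density outside the discriminant. For $G=SL(n)$ it is
\begin{equation}\label{muSL}
\mu=\pi^{-d}\,\Big|\bigwedge_{j=1}^{d}\dd\,\im\oint_{\gamma_j}\lambda\,\Big|,
\end{equation}
where $\lambda$ is the canonical one-form on the spectral curve and the $\gamma_j$ form a basis of its first homology modulo the preimages of cycles on $X$.

\begin{theorem}\label{T2}
The measure $\mu$ is locally finite. For every bounded Borel set $U\subset B_X$ whose boundary has Lebesgue measure zero,
\begin{equation}
\#\big(\mathcal R_X\cap t\cdot U\big)=\mu(U)\,t^{d}+o(t^{d}),\qquad t\to+\infty .
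\end{equation}
\end{theorem}

Thus real opers are Zariski dense in $B_X$. If the rank of $G$ is at least two, those induced from $SL(2)$ have density zero among them.

The proofs are organized as follows. A Hermitian metric on a flat bundle determines a potential for the imaginary part of $\Omega$, much as a triangulation determines a potential in \cite{BK}. A change of metric alters the potential by the differential of a volume. In Section \ref{Sgen} this produces a function $S$ on $\Z$ which is locally constant on the fibres. We cut the volume into simplices, each of which contributes a bounded dilogarithmic term, and find that $S$ is asymptotic to the sum of the areas of the two spectral curves. Hence $S$ is proper on the fibres, and Theorem \ref{T1} follows.

In Section \ref{Stype} we show that the monodromy of a large oper determines its spectral curve to leading order, however singular the curve is. Combined with pluripotential theory, this shows that few real opers lie near the discriminant. In Section \ref{SBS} we match the remaining real opers with the solutions of Bohr--Sommerfeld conditions. The transversality needed there comes from the Goldman form.

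\begin{remark}\rm
For $G=PSL(2)$ the discreteness of $\mathcal R_X$ is due to Faltings \cite{Fal}. Projective structures with Fuchsian monodromy were classified by Goldman \cite{Gol87} and located asymptotically by Dumas \cite{Dum07}. For this group Theorem \ref{T1} is due to Baba \cite{Baba}, who also allows two surfaces with the same orientation; the quasi-Fuchsian component is the subject of Bers' theorem \cite{Bers}. In higher rank Wakabayashi \cite{Wak} proved discreteness for a special class of real opers. Bohr--Sommerfeld conditions for real opers are discussed on physical grounds in \cite{Tes,GW}. We do not treat punctures, and we do not prove that real opers are eigenvalues of the quantum Hitchin Hamiltonians.
\end{remark}

\noindent{\bf Conventions.}
We embed $G$ in $SL(n,\C)$ so that it is stable under transposition, complex conjugation defines its split real form, and its diagonal matrices form a maximal torus $T$. Traces refer to this embedding. We denote by $\t$ the Lie algebra of $T$, by $T_c$ and $\t_c$ their compact parts, and by $W$ the Weyl group. We put $|q|=\max_j\|q_j\|^{1/(m_j+1)}$, so that $|t\cdot q|=t|q|$.

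Asymptotic statements refer to a sequence of real $t\to+\infty$, along which the other data may vary in compact sets. A quantity is {\it moderate} if it is at most $e^{o(t)}$. It is {\it negligible} if it is $O(e^{-ct})$ for some $c>0$. The sign $\approx$ denotes equality up to a negligible error.

\section{Opers and their WKB frames}

Let $f,\rho^\vee,e=f^*$ span a principal $\mathfrak{sl}_2$ subalgebra. Let $e_j$ be a basis of the centralizer of $e$ with $[\rho^\vee,e_j]=m_je_j$. Fix a spin structure on $\Sigma$, and let $E$ be the $G$-bundle induced from $K^{1/2}$ by $2\rho^\vee$. The suitably normalized hyperbolic metric gives a metric $h_X$ and a unitary connection $D$ on $E$. By opers we mean the flat connections
\begin{equation}
\nabla_q=D+\Phi_q+\Phi_0^*,\qquad \Phi_q=f+\sum_jq_je_j,\qquad q\in B_X .
\end{equation}
They exhaust the opers of \cite{BD} if $G$ is adjoint, and form one connected component in general; see \cite{DFK}.

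The monodromy of an oper is irreducible, and its centralizer is the centre $Z(G)$ \cite[\S3.1]{BD}. So it lies in the smooth open part of $\mathcal M$ over which ${\rm Hom}(\pi_1\Sigma,G)$ is a principal $G/Z(G)$-bundle. The opers on all $X\in\mathcal T$ form a holomorphic affine bundle over $\mathcal T$, and $\Mon$ is holomorphic on it \cite{San}. The matrix $\Phi_q(x)$ lies in the Kostant slice. Hence it is a regular element, and $q$ is determined by its invariant polynomials.

A constant gauge transformation in the one-parameter group of $\rho^\vee$ takes $\nabla_{t\cdot\vp}$ to
\begin{equation}\label{scaled}
\nabla^t_\vp=D+t\,\Phi_\vp+t^{-1}\Phi_0^* .
\end{equation}
In a uniformizing coordinate $x$, a further gauge transformation $\exp(t^{-1}c(x)e)$, independent of $\vp$, takes \eqref{scaled} to the holomorphic connection $\dd+t\Phi_\vp$.

The {\it cameral curve} $\wt X\to X$ consists of all $\lambda\in\t\otimes T_x^*X$ conjugate to the semisimple part of $\Phi_\vp(x)$. We call $\vp$ {\it regular} if $\prod_\alpha\alpha(\lambda)$, the product over all roots, has only simple zeros on $X$. These zeros are the {\it turning points}. By Bertini's theorem the other $\vp$ form a proper algebraic subset of $B_X$, the {\it discriminant}.

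For regular $\vp$ the curve $\wt X$ is smooth. It is also connected, because the direct image of its structure sheaf is the sum of $\mathcal O_X$ and of negative powers of $K$. Variation of $\lambda$ at fixed $x$ gives an isomorphism
\begin{equation}\label{dlam}
B_X\to H^0(\wt X,K_{\wt X}\otimes\t)^W,\qquad \delta\vp\mapsto\delta\lambda .
\end{equation}
Its inverse is obtained by applying to $\delta\lambda$ the differentials of the invariant polynomials at $\lambda$.

We need two local facts. For matrix systems they are classical \cite{Was,Fed}, and we recall the proofs in Appendix \ref{App}.

\begin{lemma}[Splitting]\label{split}
Fix $x_0\in X$ and $\vp_0\in B_X$. Conjugate the semisimple part of $\Phi_{\vp_0}(x_0)$ into $\t$, and let $\mathfrak l$ be its centralizer. Near $(x_0,\vp_0)$ there is a gauge transformation $s(x,\vp)+O(1/t)$, holomorphic in $(x,\vp)$, which takes $\dd+t\Phi_\vp$ to an $\mathfrak l$-valued connection $\dd+t\Lambda+\Lambda_1+O(1/t)$. Here $\Lambda=s^{-1}\Phi_\vp s$.
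\end{lemma}

For regular $\vp$, a {\it WKB frame} on a domain is a flat $G$-frame, holomorphic in $\vp$, such that
\begin{equation}\label{wkb}
\Psi=\big(s(x,\vp)+O(1/t)\big)\exp\Big(-t\int_{x_0}^x\lambda\Big),\qquad s^{-1}\Phi_\vp s=\lambda ,
\end{equation}
locally uniformly in $(x,\vp)$. By Lemma \ref{split} such frames exist near every point other than a turning point.

\begin{lemma}[Turning point]\label{turn}
Let $x_0=x_0(\vp)$ be a turning point at which $\alpha(\lambda)=0$. Let $\kappa\in G$ be the image of $\left(\begin{smallmatrix}0&-1\\1&-1\end{smallmatrix}\right)$ under the real homomorphism $SL(2)\to G$ attached to $\alpha$. Near $x_0$ there is a flat frame $\Psi$ such that, for $j=0,1,2$, the frame $\Psi\kappa^j$ is a WKB frame on a sector of opening $7\pi/6$ with vertex $x_0$. The three sectors cover a punctured disc.
\end{lemma}

\section{Symplectic potential for $\im\Omega$ and the generating function}\label{Sgen}

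\subsection{Dependence of the potential on the metric}

Consider a flat bundle of rank $n$ with a Hermitian metric $h$. In a unitary frame the connection is $\dd+a+b$, with $a$ anti-Hermitian and $b$ Hermitian. Flatness means
\begin{equation}\label{flat}
F_a+b\wedge b=0,\qquad \dd_ab=0 .
\end{equation}
On a family of such pairs over $\Sigma$ we define the real one-form
\begin{equation}
\theta(h)=\ii\int_\Sigma\tr(b\wedge\delta a).
\end{equation}
It is independent of the unitary frame, since $\dd_ab=0$. Its differential is $-\im\Omega$.

Given two metrics $h_0,h_1$, pull the flat bundle back to $[0,1]\times\Sigma$, choose a metric joining them, and put
\begin{equation}
\Vol(h_0,h_1)=\frac{2\ii}3\int_{[0,1]\times\Sigma}\tr(b\wedge b\wedge b).
\end{equation}
In a flat frame the metric is a positive matrix $H$, and the integrand is a constant multiple of the closed form $\tr(H^{-1}\dd H)^3$. The space of metrics is convex. So $\Vol$ is independent of the interpolation, which may be piecewise smooth, and
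$$\Vol(h_0,h_2)=\Vol(h_0,h_1)+\Vol(h_1,h_2).$$
Complex conjugation of the bundle and of the metrics reverses the signs of $\theta$ and $\Vol$.

\begin{lemma}\label{vol}
In any smooth family, $\delta\Vol(h_0,h_1)=\theta(h_1)-\theta(h_0)$.
\end{lemma}
\Proof By \eqref{flat},
$$\dd\tr(b\wedge\delta a)=-\tr(b\wedge\delta F_a)=2\tr(\delta b\wedge b\wedge b)=\tfrac23\,\delta\tr(b\wedge b\wedge b).$$
Apply Stokes' theorem. \QED

Now fix $X$ and write $b=b'+b''$ in types $(1,0)$ and $(0,1)$. The energy of the metric is
$$\E(h)=\ii\int_X\tr(b'\wedge b'')\geq0 .$$
For a path of metrics $h_s$, choose unitary frames in which the $\dd s$-component $\xi$ of the connection on $[0,1]\times X$ is Hermitian. Let $F_s$ be the Chern curvature of $h_s$ on the underlying holomorphic bundle. Up to normalization,
\begin{equation}\label{Don}
\mathcal D(h_0,h_1)=-\ii\int_0^1\dd s\int_X\tr(\xi F_s)
\end{equation}
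is Donaldson's functional \cite{Don}. It involves only the $(0,1)$-part of the connection.

\begin{lemma}\label{energy}
{\rm(a)} If $h$ and the $(0,1)$-part of the connection are fixed, then $\theta(h)=-\delta\E(h)$.

{\rm(b)} One has $\E(h_0)-\Vol(h_0,h_1)=\E(h_1)-\mathcal D(h_0,h_1)$.
\end{lemma}
\Proof In (a) we have $\delta a=\delta b'-\delta b''$. Hence $\tr(b\wedge\delta a)=-\delta\tr(b'\wedge b'')$.

In (b) flatness gives $\partial_sb=\dd_a\xi$. Integration by parts yields
$$\partial_s\E=-\ii\int_X\tr\big(\xi\,\dd_a(b''-b')\big),\qquad\text{while}\qquad \partial_s\Vol(h_0,h_s)=2\ii\int_X\tr(\xi\,b\wedge b).$$
The Chern connection is $\dd+a+b''-b'$, so $F_s=\dd_a(b''-b')-2\,b\wedge b$ by \eqref{flat}. The sum of the two derivatives is therefore the integrand of \eqref{Don}. \QED

At a point of $\Z$ we identify $\nabla_q$ with $\ov{\nabla_{q'}}$. The identification is unique up to $Z(G)$, which preserves the metrics. Locally it is the restriction of a smooth function on the ambient space.

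\begin{definition}
The generating function $S:\Z\to\R$ is
\begin{equation}
S=\E(h_X)+\E(h_{X'})-\Vol(h_X,\ov{h_{X'}}),
\end{equation}
where the first energy is computed for $\nabla_q$ on $X$ and the second for $\nabla_{q'}$ on $X'$.
\end{definition}

This is an analogue of the Liouville action, or renormalized volume, of a quasi-Fuchsian group \cite{TT,KS}. Lemma \ref{vol} gives
$$\delta S=(\delta\E+\theta)(h_X)+(\delta\E+\theta)(h_{X'}).$$
Applying both parts of Lemma \ref{energy} we obtain the following.

\begin{proposition}\label{const}
The function $S$ is constant along smooth arcs in a fibre of $\Z$. For arbitrary metrics $h$ and $h'$,
\begin{equation}\label{Sany}
S=\E(h)+\E(h')-\Vol(h,\ov{h'})-\mathcal D(h_X,h)-\mathcal D(h_{X'},h').
\end{equation}
\end{proposition}

\subsection{A bound for the matrix dilogarithm}

\begin{lemma}[``Dilogarithm'' lemma]\label{dilog}
Let $H_0,\dots,H_3$ be positive definite Hermitian $n\times n$ matrices, and let $H=\sum s_jH_j$ on the standard simplex. Then $\big|\int\tr(H^{-1}\dd H)^3\big|\leq C_n$, where $C_n$ depends only on $n$.
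\end{lemma}

For $n=2$ the integral is proportional to the volume of a hyperbolic tetrahedron, which for ideal vertices is the Bloch--Wigner dilogarithm. In general it is Hamida's cocycle \cite{Ham} for the Borel class. That class is known to be bounded \cite{BBI}, but we need a bound for this particular cocycle.

\medskip
\Proof The integrand is unchanged when $H$ is multiplied by a positive function. So we may take $s_0=1$ and $s_j=e^{u_j}$ with $u\in\R^3$. The matrices $P_j=s_jH^{-1/2}H_jH^{-1/2}$ are positive, and their sum is $1$. The integrand equals
$$6\ii\,\im\tr(P_1P_2P_3)\,\dd u_1\dd u_2\dd u_3 .$$
Since $\sum P_j=1$, the number $|\im\tr(P_iP_jP_k)|$ is the same for all triples of distinct indices.

The Hessian of $\log\det H$ is the quadratic form
$$c\mapsto\sum_{0\leq i<j\leq3}\tr(P_iP_j)(c_i-c_j)^2,\qquad c_0=0 .$$
Let $\epsilon(u)$ be its least eigenvalue. A corresponding unit eigenvector has $c_j^2\geq1/3$ for some $j$. For this $j$ the Hilbert--Schmidt norm satisfies $\|P_0P_j\|^2\leq\tr(P_0P_j)\leq3\epsilon$. Using a triple which contains $0$ and $j$ we get
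$$|\im\tr(P_1P_2P_3)|\leq\sqrt{3n\epsilon}.$$

By the Cauchy--Binet formula, $\det H=\sum_m c_me^{m\cdot u}$ with $c_m\geq0$ and $m\in\{0,\dots,n\}^3$. So the Hessian is the covariance matrix of $m$ for the probabilities $p_m=c_me^{m\cdot u}/\det H$. Let $L\geq1$. If all $m$ with $p_m\geq e^{-L}$ lie in one affine plane, then $\epsilon\leq Ce^{-L}$. Otherwise four affinely independent $m$ have $e^{-L}\leq p_m\leq1$, and this confines $u$ to a parallelepiped of volume at most $(2L)^3$.

Thus $\epsilon$ is bounded, and the set $\{\epsilon>Ce^{-L}\}$ has volume at most $C'L^3$, with constants depending only on $n$. Summing over integers $L$ bounds $\int\sqrt\epsilon\,\dd u$. \QED

\subsection{Growth of $S$ and the proof of Theorem \ref{T1}}

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\Phi_q$, and put
$$\mathcal A(X,q)=\frac\ii4\int_X\sum_j\lambda_j\wedge\ov{\lambda_j}.$$
This function is continuous, homogeneous of degree two, and positive for $q\neq0$. So it is comparable to $|q|^2$.

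\begin{theorem}\label{growth}
On $\Z$, locally uniformly in $(X,X')$,
\begin{equation}
S=\mathcal A(X,q)+\mathcal A(X',q')+o(t^2)\qquad\text{as }t=\max(|q|,|q'|)\to\infty .
\end{equation}
\end{theorem}
\Proof Write $q=t\cdot\vp$ and $q'=t\cdot\vp'$. We may assume that $X,X',\vp,\vp'$ converge. Let $\Phi$ be the limit of $\Phi_\vp$. We describe the construction for $X$; the one for $X'$ is the same.

{\it Choice of the metric.} Apply at each point of $X$ the flow $\dot\Phi=-[[\Phi,\Phi^*],\Phi]$, contracting with the hyperbolic metric. The flow acts by smooth gauge transformations, and $|\Phi|^2$ decreases at the rate $2|[\Phi,\Phi^*]|^2$. So for each $\epsilon>0$ there is a gauge transform $\Phi^\epsilon$ of $\Phi$, independent of $t$, with
\begin{equation}\label{normal}
|\Phi^\epsilon|\leq|\Phi|,\qquad\int_X\big|[\Phi^\epsilon,\Phi^{\epsilon*}]\big|\leq\epsilon .
\end{equation}
Apply the same gauge transformation to \eqref{scaled}, and let $h$ be the metric for which the resulting frames are unitary. In these frames the connection is $\dd+t\Phi^\epsilon+o(t)$.

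We join $h_X$ to $h$ by rescaling from $1$ to $t$ and then following the flow. Along this path the $(0,1)$-part of the connection is bounded with its derivatives, and so is $F_s$. Hence $\mathcal D(h_X,h)=O(\log t)$.

The squared norm of a matrix minus the sum of the squared moduli of its eigenvalues is a continuous function which vanishes on normal matrices. So \eqref{normal} gives
$$\lim_{\epsilon\to0}\ \limsup_{t\to\infty}\ t^{-2}\,\big|\E(h)-\mathcal A(X,q)\big|=0 .$$
By \eqref{Sany}, it remains to show that the same double limit of $t^{-2}|\Vol(h,\ov{h'})|$ is zero.

{\it Straightening.} Fix a smooth triangulation of $\Sigma$ and a number $L>1$. Subdivide every face regularly into $\lfloor t/L\rfloor^2$ triangles. The number of small triangles is $N\leq Ct^2/L^2$. Let $\hat h$ be the metric which agrees with $h$ at the vertices and is affine, in a flat frame, on each small triangle. Define $\hat h'$ from $\ov{h'}$ in the same way. The prism over a small triangle splits into three simplices, so Lemma \ref{dilog} gives
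$$|\Vol(\hat h,\hat h')|\leq CN .$$

We compute $\Vol(h,\hat h)$ by linear interpolation. Rescale a small triangle to the standard one. The connection becomes $\dd+M\dd z+o(1)$, where $M\dd z$ is a constant form proportional to the value of $\Phi^\epsilon$ at a vertex. These forms lie in a compact set which depends on $L$ but not on $\epsilon$. In a flat frame, $h$ differs by $o(1)$ in $C^1$ from $(e^{-Mz})^*e^{-Mz}$.

Up to $o(1)$, the contribution of the triangle is therefore a continuous function of $M\dd z$. This function vanishes when $M$ is normal, since all the matrices involved are then diagonal in one basis. By \eqref{normal},
$$|\Vol(h,\hat h)|\leq\big(\omega_L(\epsilon)+o(1)\big)N,\qquad\text{where }\omega_L(\epsilon)\to0\text{ as }\epsilon\to0 .$$
The same holds for $\Vol(\hat h',\ov{h'})$. So the double limit is at most $C/L^2$, and $L$ is arbitrary. \QED

\noindent{\bf Proof of Theorem \ref{T1}.}
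By Proposition \ref{const}, $S$ is constant on each irreducible component of a fibre. By Theorem \ref{growth} this component is bounded. It is thus a compact irreducible analytic subset of a vector space, that is, a point. So the fibres are discrete.

Locally $\Z$ is cut out by $d$ equations in a manifold of dimension $6g-6+d$. As the fibres are discrete, each irreducible component $\Z_1$ has dimension exactly $6g-6$. Its projection is open by Remmert's open mapping theorem.

We next estimate $\dd S$ along an arc in $\Z$ lying over a compact subset of the base. At a given point of the arc put $t=1+\max(|q|,|q'|)$, and keep this $t$ fixed. Use \eqref{Sany} with the metrics for which the gauge \eqref{scaled} is unitary. By Lemma \ref{vol}, $\dd S$ is the sum of the one-form $\dd\E+\theta-\dd\mathcal D$ in the variables $(X,\vp)$ and of the same form in $(X',\vp')$. The coefficients of this form are $O(t^2)$. By Lemma \ref{energy}(a) it vanishes in the $\vp$-directions. With Theorem \ref{growth} this gives
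\begin{equation}\label{gron}
|\dd S|\leq C(1+|S|)\,\big(|\dd X|+|\dd X'|\big).
\end{equation}

The pull-back of $\Z_1$ to a real-analytic path is a semianalytic curve, hence a locally finite graph with smooth open edges. By openness, a lift can be prolonged from each of its points. Along a lift defined on a half-open interval, $S$ is bounded by \eqref{gron}. Hence $q$ and $q'$ are bounded. The limit set of the lift is then a nonempty connected subset of a discrete fibre, so the lift extends to the endpoint. Therefore the whole path lifts. Surjectivity follows, since any two points of the base are joined by such a path. \QED

\section{The spectral curve as an asymptotic invariant of the monodromy}\label{Stype}

From now on $X$ is fixed and $B=B_X$. The following definition is an elementary substitute for the harmonic maps to buildings of \cite{KNPS}; for rank one compare \cite{Dum17}.

\subsection{Flat bundles with a type}

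\begin{definition}
Let $\{\lambda_1,\dots,\lambda_r\}$ be the eigenvalues of a Higgs field on $X$. A sequence of flat Hermitian bundles of rank $r$ has {\rm type} $\{\lambda_j\}$ if the following conditions hold.
\begin{enumerate}
\item Parallel transport along paths of length $\ell\leq1$ has norm at most $e^{Ct\ell+o(t)}$.
\item Every $x_0$ outside a finite set is the centre of a disc carrying flat bases $y_j$ such that, uniformly in $x$ and $c_j$,
$$\Big|\sum_jc_jy_j(x)\Big|=e^{o(t)}\max_j|c_j|\exp\Big(-t\re\int_{x_0}^x\lambda_j\Big).$$
\end{enumerate}
\end{definition}

Duals, tensor products and exterior powers of such bundles again have a type. Complex conjugation preserves the type.

\begin{lemma}\label{hastype}
If $\vp\to\vp_0$, then in every representation of $G$ the connections $\nabla^t_\vp$ have the type given by the eigenvalues of $\Phi_{\vp_0}$.
\end{lemma}
\Proof The first condition is clear from \eqref{scaled}. Take $x_0$ near which the set of roots vanishing on $\lambda$ is constant for $\vp_0$, and apply Lemma \ref{split}. For $\vp_0$, the matrix $\Lambda$ is the sum of a central element $\lambda$ of $\mathfrak l$ and a regular nilpotent element of $\mathfrak l$. A holomorphic gauge transformation independent of $t$ makes the nilpotent part constant. A constant one then makes it as small as we please. So a flat frame differs from $\exp(-t\int\lambda)$ by a factor which is moderate together with its inverse. \QED

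\begin{lemma}[``Dominant coordinate'' lemma]\label{dom}
Consider bundles with a type. Let $\sigma$ be a flat section on the universal cover which spans a flat line subbundle on $X$ and has norm $1$ at a base point.

{\rm(a)} If a term of the expansion $\sigma=\sum c_jy_j$ has norm $e^{o(t)}|\sigma|$ at $x_0$, then it has norm $e^{o(t)}|\sigma|$ on a fixed disc about $x_0$.

{\rm(b)} If $\sigma$ is single-valued, then $|\sigma|=e^{o(t)}$ uniformly on $X$.
\end{lemma}
\Proof It suffices to argue along subsequences. By the first condition we may assume that $t^{-1}\log|\sigma|$ converges locally uniformly to a Lipschitz function $u$. By the second, away from a discrete set $u$ is locally a maximum of finitely many harmonic functions. So $u$ is subharmonic everywhere.

Deck transformations change $u$ by constants. Its Laplacian is therefore an exact positive measure on $X$, and must vanish. Thus $u$ is harmonic, and both statements follow from the maximum principle. \QED

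\begin{proposition}\label{rigid}
Suppose that two sequences $V$, $V'$ have types $\{\lambda_j\}$, $\{\lambda'_j\}$, and that their monodromies have equal characters. Then the two types coincide.
\end{proposition}
\Proof We first reduce to semisimple monodromy. Let $V_1\subset V$ be a flat subbundle of rank $k$, and apply Lemma \ref{dom}(a) to $\bigwedge^kV_1$. If the Pl\"ucker coordinate with index set $I$ is the largest at $x_0$, then $V_1$ has a basis
$$w_i=y_i+\sum_{j\notin I}c_{ij}y_j,\qquad i\in I.$$
The $c_{ij}$ are ratios of Pl\"ucker coordinates, so $|c_{ij}y_j|\leq e^{o(t)}|y_i|$ on the disc. We may therefore replace the $y_i$ by the $w_i$ in the definition of the type. It follows that $V_1\oplus V/V_1$, with the induced metrics, has the same type as $V$. After finitely many such steps both bundles are semisimple. There is then a flat isomorphism $J:V\to V'$.

Write $J$ in the bases $y_j$, $y'_j$ at a general point $x_0$, and perform Gaussian elimination with complete pivoting. After reordering the bases we get $J=N_-\,{\rm diag}(p_1,\dots,p_r)\,N_+$. Here $N_\pm$ are unitriangular with entries of modulus at most $1$, and $|p_{k+1}|\leq2|p_k|$. So the $k$-th leading principal minor is comparable to the largest minor of order $k$.

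Pass to a subsequence with fixed orderings, and apply both parts of Lemma \ref{dom} to $\bigwedge^kJ$. They show that
$$\re\int_{x_0}^x\sum_{j\leq k}(\lambda_j-\lambda'_j)=0$$
near $x_0$, for every $k$. Hence $\lambda_k=\lambda'_k$. \QED

\subsection{Real opers near the discriminant}

Let $\chi$ be a closed embedding of $\mathcal M$ in an affine space, defined over $\R$. On $B\times\ov B\simeq\C^d$ consider the plurisubharmonic functions
\begin{equation}
u_t(\vp,\vp')=\frac1t\log\Big|\chi\big(\Mon(X,t\cdot\vp)\big)-\ov{\chi\big(\Mon(X,t\cdot\vp')\big)}\Big| .
\end{equation}
Their poles are isolated by Theorem \ref{T1}. We identify $B$ with the diagonal, which is a real form $\R^d$ of $\C^d$. Fix an open ball $\mathbb B\subset\C^d$.

\begin{corollary}\label{lower}
There is a constant $C$ such that $u_t\leq C$ on $\mathbb B$ for large $t$, and such that on each compact subset of $\mathbb B\setminus\R^d$ one has $u_t\geq-C$ for all sufficiently large $t$.
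\end{corollary}
\Proof Let $\varrho$ and $\varrho'$ be the monodromy representations of $\nabla^t_\vp$ and $\ov{\nabla^t_{\vp'}}$. On fixed generators their norms are at most $e^{C_0t}$. This gives the upper bound.

Let $\mathcal Y$ be the algebraic set of pairs of representations with the same image in $\mathcal M$. The H\"ormander--\L ojasiewicz inequality \cite{Hor} provides $c,k,l>0$ such that
$$|\chi(\varrho)-\chi(\varrho')|\geq c\,{\rm dist}\big((\varrho,\varrho'),\mathcal Y\big)^k\,(1+|\varrho|+|\varrho'|)^{-l}.$$
So for any $C_1$ we can choose $C$ such that $u_t<-C$ places $(\varrho,\varrho')$ within $e^{-C_1t}$ of a point $(\varrho_1,\varrho'_1)\in\mathcal Y$.

Suppose that $u_t<-C$ along a sequence $(\vp,\vp')\to(\vp_0,\vp_0')$. Fix finitely many representations of $G$ whose characteristic polynomials generate the invariant polynomials on the Lie algebra. In each of them the metric is a $\varrho$-equivariant family $H$ of positive matrices on the universal cover, and $|H^{\pm1}|\leq e^{O(t)}$ on compact sets. A partition of unity turns it into a $\varrho_1$-equivariant family. If $C_1$ is large enough, depending only on $\mathbb B$, the two families are in the ratio $1+o(1)$ near a fundamental domain.

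By Lemma \ref{hastype}, $\varrho_1$ then has the type of $\vp_0$. Likewise $\varrho_1'$ has the type of $\vp_0'$. Proposition \ref{rigid} gives $\vp_0=\vp'_0$, so the limit lies in $\R^d$. \QED

Recall the Bedford--Taylor capacity
$${\rm Cap}(O)=\sup\Big\{\int_O(\dd\dd^cv)^d:\ v\text{ plurisubharmonic on }\mathbb B,\ 0\leq v\leq1\Big\}.$$
It is finite on relatively compact sets, and a compact pluripolar set has neighbourhoods of arbitrarily small capacity \cite{BT}.

\begin{proposition}\label{cap}
There is a constant $C'$ such that, for every compact $Q\subset\R^d$ and every open $O$ with $Q\subset O\Subset\mathbb B$,
$$\limsup_{t\to\infty}\,t^{-d}\,\#(\mathcal R_X\cap t\cdot Q)\leq C'\,{\rm Cap}(O).$$
\end{proposition}
\Proof Write points of $\C^d$ as $\xi+\ii\eta$. Choose a smooth $f_0:\R^d\to[-1,1]$ equal to $1$ on $Q$ and to $-1$ outside a small neighbourhood of $Q$. Let $\vartheta$ be a smooth convex function which vanishes on $(-\infty,0]$ and has $\vartheta(1)=1$. Let $0\leq\beta\leq 1$ be a cutoff equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$. For large $L$ the function
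$$f=\vartheta\big(f_0(\xi)+L|\eta|^2\big)\,\beta(L|\eta|^2)$$
is supported in $O$ and is plurisubharmonic near $\R^d$. It equals $1$ on $Q$ and is at most $\vartheta(3/2)$.

Put $v=\max(u_t,-C-1)$ and $w=\max(u_t,-m)$ with $m>C+1$. For large $t$, Corollary \ref{lower} shows that $v=w$ wherever $f$ fails to be plurisubharmonic. Hence
$$\int f\big((\dd\dd^cv)^d-(\dd\dd^cw)^d\big)=\sum_{j=0}^{d-1}\int(v-w)\,\dd\dd^cf\wedge(\dd\dd^cv)^j\wedge(\dd\dd^cw)^{d-1-j}\geq0 .$$
As $m\to\infty$, the measure $(\dd\dd^cw)^d$ tends to $(\dd\dd^cu_t)^d$. With the usual normalization of $\dd^c$, the latter has mass at least $t^{-d}$ at each pole of $u_t$ \cite[Ch.~III]{Dem}. Therefore
$$t^{-d}\,\#(\mathcal R_X\cap t\cdot Q)\leq\int f\,(\dd\dd^cv)^d\leq\vartheta(3/2)\,(2C+1)^d\,{\rm Cap}(O).$$
\QED

\section{Bohr--Sommerfeld conditions and the Weyl law}\label{SBS}

\subsection{The torus of phases and the measure $\mu$}\label{Storus}

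Let $\vp$ be regular. Let $\F$ be the sheaf on $X$ of $W$-equivariant locally constant maps $z:\wt X\to T_c$ such that $\alpha(z)=1$ wherever $\alpha(\lambda)=0$. The group $H^1(X,\F)$ is a compact Lie group with Lie algebra $H^1(\wt X,\t_c)^W$. We denote its identity component by $\T$. These groups are locally constant in $\vp$.

By \eqref{dlam} and the Hodge decomposition, the period map
\begin{equation}
p(\vp)=[\ov\lambda-\lambda]\in H^1(\wt X,\t_c)^W
\end{equation}
is a local diffeomorphism.

\begin{definition}\label{defmu}
On the regular locus, $\mu$ is the pull-back of the Haar probability measure of $\T$ under $\exp\circ\,p$. The discriminant has $\mu$-measure zero.
\end{definition}

\begin{lemma}\label{conn}
If $G$ is simply connected, then $H^1(X,\F)=\T$.
\end{lemma}
\Proof Let $\F^0\subset\F$ be the subsheaf with connected stalks. The quotient is supported at the turning points, so $H^1(\F^0)\to H^1(\F)$ is onto. The exponential sequence embeds $\pi_0H^1(\F^0)$ in the $W$-coinvariants of the coroot lattice.

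At a turning point with root $\alpha$, take the section $\exp(2\pi\ii y)$ of $\F/\F^0$, with $y$ real and $\alpha(y)=1$. Its coboundary in $H^1(\F^0)$ maps to zero in $H^1(\F)$. Its class in the coinvariants is $\pm(y-s_\alpha y)=\pm\alpha^\vee$. Every $W$-orbit of roots occurs at some turning point, because the product of the $\alpha(\lambda)$ over the orbit is a section of a positive power of $K$. So these classes generate the coinvariants. \QED

\subsection{The Voros class}

Let $\vp$ vary in a small ball about a regular point. Choose a finite cover of $X$ by small convex discs $U_k$ such that each turning point lies in one disc and outside the closures of the others. On a neighbourhood of the closure of $U_k$ take the frame $\Psi_k$ of Lemma \ref{turn} if $U_k$ contains a turning point, and a WKB frame otherwise. Let $x_k\in U_k$ be the base point in \eqref{wkb}. We take the ordinary discs so small that each overlap with a turning-point disc is relatively compact in one of its three sectors.

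For $z\in\F(U_k)$ and a variation $\delta$ of $\vp$, put
\begin{equation}
J_k(z)=\ov{\Psi_k}\,z\,\Psi_k^{-1},\qquad w_k=\delta\Psi_k\,\Psi_k^{-1}.
\end{equation}
Then $J_k(z)$ is a flat isomorphism from $\nabla=\nabla^t_\vp$ to $\ov\nabla$, and $\dd_\nabla w_k=-\delta\nabla$. Neither expression changes when $\Psi_k$ is replaced by $\Psi_k\kappa$, since $\kappa$ is real and commutes with $z$. So, away from the turning points, $J_k(z)$ is bounded, and Cauchy's estimates in $\vp$ give
\begin{equation}\label{wk}
w_k=-t\,\Ad(s)\,\ell_k+O(1),\qquad\ell_k=\delta\int_{x_k}^x\lambda .
\end{equation}
Transport across a disc of radius $r$ costs a factor at most $e^{Crt}$, and $r$ is arbitrary. Hence $J_k(z)$ and $w_k$ are moderate on the whole of $U_k$, with all their derivatives.

On an overlap $U_k\cap U_l$ we have two WKB frames $\Psi$ and $\Psi'$. After multiplying $\Psi'$ by a real representative of an element of $W$, they have the same $\lambda$. By \eqref{wkb} the constant matrix $\Psi^{-1}\Psi'$ has a Gauss decomposition $n_-\tau_{kl}n_+$. Its unipotent factors, transported to the point $x$, are bounded. Their root coordinates are constant multiples of $\exp(t\int^x\alpha(\lambda))$, and a nonconstant harmonic function has no local maximum. So these coordinates are negligible on compact subsets, and
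$$\Psi'(\Psi\tau_{kl})^{-1}\approx1,\qquad\tau_{kl}=\exp\Big(t\int_{x_k}^{x_l}\lambda+O(1)\Big).$$
The element $\tau_{kl}\in T$ is holomorphic in $\vp$. It follows that
\begin{equation}\label{glue}
J_k(z_k)^{-1}J_l(z_l)\approx\Psi\,z_k^{-1}v_{kl}\,z_l\,\Psi^{-1},\qquad v_{kl}=\ov{\tau_{kl}}\,\tau_{kl}^{-1}\in T_c .
\end{equation}

Thus $(v_{kl})$ is a \v Cech cochain of $\F$ with negligible coboundary. The cochains form a fixed compact torus, in which the cocycles are a closed subgroup. Project $(v_{kl})$ to the nearest cocycle and denote its class by $\mathcal V_t(\vp)$. We call it the {\it Voros class}.

The whole construction lifts to the universal cover of $G$. So $\mathcal V_t(\vp)\in\T$ by Lemma \ref{conn}, and
\begin{equation}\label{Vor}
\mathcal V_t(\vp)=\exp\big(t\,p(\vp)+r_t(\vp)\big),\qquad r_t\text{ bounded in }C^1 .
\end{equation}
The {\it Bohr--Sommerfeld condition} is the equation $\mathcal V_t(\vp)=1$.

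\begin{proposition}\label{nec}
Let $\vp_1\approx\vp\approx\vp_2$, and let $J$ be a flat isomorphism from $\nabla^t_{\vp_1}$ to $\ov{\nabla^t_{\vp_2}}$. Then $J\approx J_k(z_k)$ on $U_k$, where the $z_k$ are moderate sections of the sheaf $\F_\C$ defined like $\F$ with $T$ in place of $T_c$. Consequently $\mathcal V_t(\vp)\approx1$.
\end{proposition}
\Proof We may pass to subsequences and assume that $\vp$ converges. Write
$$J=\ov{\Psi_k(\vp_2)}\,C_k\,\Psi_k(\vp_1)^{-1},\qquad C_k\in G\text{ constant}.$$
As $w_k$ is moderate, $\Psi_k(\vp_i)\Psi_k(\vp)^{-1}\approx1$. So we can use the frames at $\vp$.

Take a representation $V$ of $G$. In a WKB frame, the block of $J$ between weights $\nu$ and $\nu'$ has size ${\rm const}\cdot\exp(t\re\int(\nu-\nu')(\lambda))$. For $\nu\neq\nu'$ the form $(\nu-\nu')(\lambda)$ is not identically zero. Otherwise, $\wt X$ being connected, $\lambda$ would take values in a proper $W$-invariant subspace of $\t$, and some root would vanish on it identically. By Lemma \ref{dom}(b), $|J|$ is constant on $X$ up to a factor $e^{o(t)}$. Hence, away from the turning points,
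\begin{equation}\label{offd}
\text{the blocks of $J/|J|$ with $\nu\neq\nu'$ are negligible.}
\end{equation}

We claim that $J$ is moderate. If not, then along a subsequence some simple root is at least $ct$ on the Cartan projection of $J$ at a base point. Let $V$ be irreducible, with highest weight a positive multiple of the corresponding fundamental weight. The ratio of the second singular value of $J$ to the first is negligible at the base point. It is then negligible everywhere, by Lemma \ref{dom}(b) for $J$ and $\bigwedge^2J$.

So $J/|J|$ is negligibly close to a map of rank one, whose image varies continuously in the closed $G$-orbit of $\mathbb P(V)$. By \eqref{offd} this image is close to a single weight space. Its weight is a locally constant $W$-equivariant function on $\wt X$ with small discs removed, and is therefore zero. But the closed orbit is disjoint from the projectivized zero weight space, since its $T$-fixed points have extremal weights. This proves the claim.

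For $\nu\neq\nu'$, the function $\re\int_{x_k}^x(\nu-\nu')(\lambda)$ takes both signs on a disc about $x_k$. It also does so on any sector of opening greater than $\pi$ at a turning point $x_k$, because it vanishes there to order at least one in $x$. Hence $C_k$ is moderate and its off-diagonal blocks are negligible. Thus $\Ad(C_k)$ fixes a given regular element of $\t$ up to a negligible error, and $C_k\approx z_k\in T$.

At a turning point the same holds for $\kappa^{-1}C_k\kappa$. This forces $\alpha(z_k)\approx1$, and we may take $\alpha(z_k)=1$. By \eqref{offd}, the holomorphic section $\Psi_k(C_k-z_k)\Psi_k^{-1}$ is negligible away from the turning point. By the maximum principle it is negligible on $U_k$. So $J\approx J_k(z_k)$.

Finally, \eqref{glue} gives $v_{kl}\approx z_kz_l^{-1}$. Taking unitary parts we obtain $\mathcal V_t(\vp)\approx1$. \QED

\subsection{Transversality via the Goldman form}

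Suppose now that $\mathcal V_t(\vp)=1$. Choose $z^0_k\in\F(U_k)$ with $v_{kl}\approx z_k^0(z_l^0)^{-1}$. By \eqref{glue} the maps $J_k(z_k^0)$ agree on overlaps up to negligible errors. Gluing them with cutoff functions gives a smooth isomorphism $J$ of $G$-bundles. It is moderate, and $J^{-1}\circ\ov\nabla\circ J\approx\nabla$ in every $C^m$ norm. For $\xi,\eta\in B$ put
$$v(\xi)=\delta_\xi\nabla,\qquad v'(\eta)=J^{-1}\,\ov{v(\eta)}\,J .$$
These forms have types $(1,0)$ and $(0,1)$. The first is $\dd_\nabla$-closed, and the second is closed up to a negligible error.

\begin{lemma}\label{gram}
For bounded $\xi$ and $\eta$,
\begin{equation}\label{pair}
\Omega\big(v(\xi),v'(\eta)\big)=\frac{t^2}{|W|}\int_{\wt X}\tr\big(\delta_\xi\lambda\wedge\ov{\delta_\eta\lambda}\big)+O(t).
\end{equation}
The leading term is a nondegenerate pairing.
\end{lemma}
\Proof Let $\beta_k$ be a partition of unity subordinate to the cover. Then
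$$v(\xi)+\dd_\nabla\sum_k\beta_kw_k=\sum_k\dd\beta_k\,w_k .$$
The right side is supported away from the turning points. By \eqref{wk} it equals $t\Ad(s)\zeta_\xi+O(1)$, where the form
$$\zeta_\xi=-\sum_k\ell_k\,\dd\beta_k=\delta_\xi\lambda-\dd\sum_k\beta_k\ell_k$$
is cohomologous to $\delta_\xi\lambda$ on $\wt X$.

On its support $\ov s^{\,-1}Js$ is within $O(1/t)$ of $T_c$. So, up to exact and negligible terms, $v'(\eta)$ equals $t\Ad(s)\ov{\zeta_\eta}+O(1)$. Substitution in \eqref{Om} gives \eqref{pair}. Multiplied by $\ii$, the leading term is positive definite by \eqref{dlam}. \QED

\begin{lemma}\label{gap}
Sections $u$ of ${\rm ad}\,E$ satisfy $\|u\|_{L^2}\leq C\|\dd_\nabla u\|_{L^2}$, uniformly for large $t$.
\end{lemma}
\Proof Otherwise there are sections of norm $1$ with $\dd_\nabla u\to0$. By the $(0,1)$-part of \eqref{scaled} and ellipticity, a subsequence converges in $W^{1,2}$ to a nonzero holomorphic section. By the $(1,0)$-part, the limit commutes with $\Phi$. It thus defines a $W$-equivariant $\t$-valued holomorphic function on $\wt X$, which is bounded near the ramification points because its eigenvalues are. Such a function is a $W$-invariant constant, hence zero. This is a contradiction. \QED

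\begin{proposition}\label{suff}
If $\mathcal V_t(\vp)=1$, there is a pair $(\vp_1,\vp_2)\approx(\vp,\vp)$ with $\nabla^t_{\vp_1}\simeq\ov{\nabla^t_{\vp_2}}$. For large $t$ it is unique, and $\vp_1=\vp_2$.
\end{proposition}
\Proof Consider the de Rham complex of $({\rm ad}\,E,\nabla)$. By Lemma \ref{gap} its Laplacian is uniformly positive in degree $0$. By duality the same holds in degree $2$. So the first cohomology has dimension $d$, and the nonzero spectrum in degree $1$ is bounded below. The coefficients of the Laplacian grow polynomially in $t$. Hence its Green operator, and the orthogonal projection $\Pi$ onto closed one-forms, have polynomially bounded norms on each Sobolev space.

For $u\in W^{3,2}({\rm ad}\,E)$ and $\xi,\eta\in B$ define the $W^{2,2}$ one-form
$$\mathcal N(u,\xi,\eta)=(Je^u)^{-1}\circ\ov{\nabla^t_{\vp+\eta}}\circ Je^u-\nabla^t_{\vp+\xi}.$$
Then $\mathcal N(0)$ is negligible, and the second derivatives of $\mathcal N$ are moderate on the unit ball. Up to a negligible operator, the derivative of $\Pi\mathcal N$ at $0$ is
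\begin{equation}\label{lin}
(u,\xi,\eta)\mapsto\dd_\nabla u-v(\xi)+\Pi v'(\eta).
\end{equation}

Pair the right side, by means of $\Omega$, with the forms $v(\xi')$ and $v'(\eta')$. Forms of equal type pair to zero, and exact forms contribute negligibly. So Lemma \ref{gram} controls $\eta$ and $\xi$, and then Lemma \ref{gap} controls $u$. Thus \eqref{lin} is injective, with moderate inverse on its image. It is onto the closed forms because $2\dim B=d$.

By the inverse function theorem, $\Pi\mathcal N$ has exactly one zero in a ball whose inverse radius is moderate, and this zero is negligible. Let $\omega$ be the value of $\mathcal N$ there. It is a negligible difference of two flat connections, so
$$\dd_\nabla\omega=-[v(\xi),\omega]-\omega\wedge\omega .$$
Since $\Pi\omega=0$, we have $\|\omega\|_{W^{2,2}}\leq t^C\|\dd_\nabla\omega\|_{W^{1,2}}$. The right side is a negligible multiple of $\|\omega\|_{W^{2,2}}$. So $\omega=0$, which proves existence.

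Now let $J_1$ be an isomorphism for any pair $(\vp_1,\vp_2)\approx(\vp,\vp)$, and let $z_k$ be given by Proposition \ref{nec}. The cochain $z_k/z_k^0$ has negligible coboundary. So it is negligibly close to an element of $H^0(X,\F_\C)$. This group is $Z(G)$, since $\wt X$ is connected and every root occurs at a ramification point.

After multiplying $J_1$ by a central element we therefore have $J_1=Je^u$ with $u$ negligible. The derivatives of $u$ are negligible too, by the flatness equation. Hence $(u,\vp_1-\vp,\vp_2-\vp)$ is the zero found above. This proves uniqueness. Complex conjugation shows that $(\vp_2,\vp_1)$ is also a solution, so $\vp_1=\vp_2$. \QED

\subsection{Proof of Theorem \ref{T2}}

First let $U$ be relatively compact in one of the small regular balls considered above. Since $p$ is a diffeomorphism there, \eqref{Vor} has three consequences:
\begin{itemize}
\item the equation $\mathcal V_t=1$ has $\mu(U)t^d+o(t^d)$ solutions in $U$;
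\item distinct solutions are at distance at least $c/t$;
\item a point of $U$ with $\mathcal V_t\approx1$ is negligibly close to a solution.
\end{itemize}
We claim that, for large $t$ and in a neighbourhood of the closure of $U$, every point of $t^{-1}\cdot\mathcal R_X$ is within $t^{-2}$ of a solution, and every solution is within $t^{-2}$ of exactly one such point. Indeed, a sequence of counterexamples would contradict Proposition \ref{nec} or Proposition \ref{suff}. This proves the theorem for $U$. By finite additivity it holds whenever $U$ is relatively compact in the regular locus.

Proposition \ref{cap} now bounds $\mu(U)$ uniformly over all such $U$ in a given bounded set. So $\mu$ is locally finite.

Finally let $U$ be arbitrary, and let $P$ be the intersection of its closure with the discriminant. The set $P$ lies in an algebraic hypersurface of $B\times\ov B$, so it is pluripolar. Given $\epsilon>0$, Proposition \ref{cap} provides a neighbourhood $Q$ of $P$ in $B$, which we take to be a finite union of closed balls, such that
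$$\limsup_{t\to\infty}t^{-d}\,\#(\mathcal R_X\cap t\cdot Q)\leq\epsilon,\qquad\mu(Q)\leq\epsilon .$$
The theorem holds for $U\setminus Q$. Letting $\epsilon\to0$ completes the proof. \QED

\section{$SL(n)$}

For $G=SL(n)$ and regular $\vp$, let $\wh X\to X$ be the spectral curve $\det(\lambda-\Phi_\vp)=0$. Sections of $\F$ are the locally constant $U(1)$-valued functions on $\wh X$ whose norm is $1$. The norm is surjective on stalks and on global sections. So $\T$ is the kernel of the norm map
$$H^1(\wh X,U(1))\to H^1(X,U(1)).$$
Its character group is $H_1(\wh X,\mathbb Z)$ modulo the preimages of cycles on $X$, and Definition \ref{defmu} becomes \eqref{muSL}. By \eqref{Vor}, the Bohr--Sommerfeld condition reads
\begin{equation}
t\,\im\oint_{\gamma_j}\lambda+r_{t,j}(\vp)\in\pi\mathbb Z,\qquad j=1,\dots,d ,
\end{equation}
with $r_{t,j}$ bounded in $C^1$. Locally in the regular locus, and for large $t$, real opers are thus labelled by $d$ integers.

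\begin{remark}\rm
The following comparisons are not used above. In rank one these integers play the role of train track coordinates of the multicurve in Goldman's classification \cite{Gol87}. In general, the duality of Hitchin fibres \cite{DP} identifies $\mu$ with the direct image of the suitably normalized Liouville measure of the Hitchin system for the Langlands dual group. In this sense Theorem \ref{T2} is the Weyl law for the conjectural spectrum of \cite{Tes,EFK1,EFK2}.
\end{remark}

\appendix
\section{Construction of the local frames}\label{App}

\noindent{\bf Proof of Lemma \ref{split}.}
Let $\sigma\in\t$ be the semisimple part, and let $\mathfrak m$ be the sum of the nonzero eigenspaces of ${\rm ad}\,\sigma$. The map $(u,\Lambda)\mapsto\Ad(e^u)\Lambda$ on $\mathfrak m\times\mathfrak l$ is a local isomorphism at $(0,\Phi_{\vp_0}(x_0))$. This gives $s$, and the connection becomes $\dd+t\Lambda+s^{-1}\dd s$. A constant conjugation and a shrinking of the neighbourhood make $\Lambda-\sigma$ as small as we please.

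The condition that a further gauge transformation $e^u$, $u\in\mathfrak m$, remove the $\mathfrak m$-component has the form
$$\partial_xu+t[\sigma,u]=-t[\Lambda-\sigma,u]+R,\qquad R=O(1+t|u|^2),\quad\partial_uR=O(1+t|u|).$$
Take a small square about $x_0$ with no side parallel to a line $\re(cx)=0$, where $c$ runs over the eigenvalues of ${\rm ad}\,\sigma$ on $\mathfrak m$. Integrate the $c$-component along segments issuing from the vertex where $\re(cx)$ is least. This inverts the left side on bounded holomorphic functions, with norm $O(1/t)$ independently of the size of the square. The equation becomes a contraction on a ball $|u|\leq C/t$, and its fixed point is holomorphic in $(x,\vp)$. \QED

\noindent{\bf Proof of Lemma \ref{turn}.}
Here $\mathfrak l$ is the sum of its centre and the $\mathfrak{sl}_2$ of $\alpha$. The central part of the split connection is integrated by a quadrature. The other part is a traceless $2\times2$ system with a simple turning point.

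There are three curves from $x_0$ on which $\zeta=\int_{x_0}^x\alpha(\lambda)$ is real. Near one of them choose the sign so that $\zeta>0$. Every small $\zeta$ with $|\arg\zeta|<3\pi/2$ can be reached from a fixed point of the positive axis by a path which avoids $0$ and on which $\re\zeta$ decreases. The Liouville--Green theorem \cite{Fed} gives a solution which is recessive along the curve and has the WKB asymptotics locally uniformly in this region. The region contains a sector of half-opening $11\pi/12$ in $x$.

We obtain solutions $y_0,y_1,y_2$. Two consecutive ones have independent WKB asymptotics on a common sector of opening $7\pi/6$. So their Wronskians are nonzero constants up to $O(1/t)$. We can therefore rescale the solutions, preserving the form of their asymptotics, so that
$$y_0+y_1+y_2=0,\qquad\det(y_0,y_1)=1 .$$
Then $(y_j,y_{j+1})=(y_0,y_1)\kappa^j$, as required. \QED

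\end{document}
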